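\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\theta^{(p)}}
\newcommand{\tc}{\theta^{(c)}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Lip}{Lip}

\title[Non-uniqueness in law for critical drifts]{Everywhere non-uniqueness in law for SDEs with divergence-free drift in the critical space $C_tL^d_x$}
\author{Claude}
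\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\ge 2$ we build an arbitrarily small divergence-free drift $b\in C([0,1];L^d(\R^d))$ such that uniqueness in law for $dX=b\,dt+\sqrt2\,dW$ fails from every point of space-time. In fact every continuous curve is followed almost surely, to any prescribed accuracy, by some weak solution. Hence the conditional uniqueness theorems known at this endpoint of the Ladyzhenskaya--Prodi--Serrin scale cannot be made unconditional. The proof rests on the idea of Pitcho and Sorella of running convex integration for many nonnegative densities and one vector field, followed by the superposition principle. Our drift also lies in $L^p_{t,x}$ for all $p<d+1$. We show that this is optimal: for divergence-free drifts in $L^{d+1}_{t,x}$, uniqueness in law holds from almost every point.
\end{abstract}

\maketitle

\noindent\textbf{Keywords:} critical drift, uniqueness in law, Fokker--Planck equation, convex integration, superposition principle.

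\medskip\noindent
{\sc MSC (2020): 60H10 - 35A02 - 35Q84 - 35D30.}

\section{Introduction}

This paper deals with the stochastic differential equation
\begin{equation}\label{sde}
dX_t=b(t,X_t)\,dt+\sqrt2\,dW_t,
\end{equation}
where $b:[0,1]\times\R^d\to\R^d$ is a given Borel vector field, and with the Fokker--Planck equation for its marginals,
\begin{equation}\label{fp}
\partial_t\rho+\diver(b\rho)=\Delta\rho .
\end{equation}
Solutions of \eqref{fp} are always distributional, with $\rho$ and $b\rho$ integrable. For \eqref{sde} we use the usual notion.

\begin{definition}\label{d:weak}
A \emph{weak solution} of \eqref{sde} on $[s,T]$ is a continuous adapted process $X$, defined on a filtered probability space carrying an $(\mathcal F_t)$-Brownian motion $W$, such that almost surely $\int_s^T|b(t,X_t)|\,dt<\infty$ and \eqref{sde} holds in integral form. \emph{Uniqueness in law holds from} $(s,x)$ if all weak solutions with $X_s=x$ have the same law.
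\end{definition}

The noise makes \eqref{sde} well posed for drifts with no differentiability. Krylov and R\"ockner \cite{KR05} developed the theory for $b\in L^q_tL^p_x$ under the subcritical Ladyzhenskaya--Prodi--Serrin condition
\[
\frac dp+\frac2q<1 .
\]
The critical case, where equality holds, is harder, above all at the endpoint $(p,q)=(d,\infty)$. Stochastic Lagrangian flows for critical drifts were constructed in \cite{BFGM19}, and time-independent drifts in $L^d$ were treated in \cite{Kr21}. For $d\ge3$ and $b\in C_tL^d_x$, R\"ockner and Zhao \cite{RZ23,RZ25} constructed from every point a solution, even a strong one, which is unique \emph{among the solutions satisfying a Krylov-type estimate} on the occupation measure. There are results in the same spirit for the larger classes of form-bounded and Morrey drifts \cite{KM22,Kr26}. Such uniqueness theorems are called conditional, see the discussion in \cite[Chapter 5]{Kr26}. To our knowledge it has remained open whether the condition can be dropped for $b\in C_tL^d_x$, that is, whether uniqueness in law holds in the sense of Definition \ref{d:weak}.

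The closest counterexamples are supercritical. Using convex integration, L\"u, R\"ockner and Zhu \cite{LRZ25}, L\"u and R\"ockner \cite{LR25} and L\"u \cite{Lu26} obtained non-uniqueness in law for divergence-free drifts, reaching the classes $C_tL^s_x\cap L^q_tL^p_x$ with $s<d$ and $d/p+1/q>1$. At the critical scaling, the recent counterexample of Luo and Zhao \cite{LZ26} concerns strong solvability.

We prove that uniqueness in law fails in $C_tL^d_x$. It fails for small divergence-free drifts, from every starting point, and so badly that the equation puts no visible constraint on the trajectories.

\begin{theorem}\label{t:main}
Let $d\ge2$ and $\eps_0>0$. There is a divergence-free vector field $b$ with
\begin{equation}\label{class}
b\in C([0,1];L^d(\R^d)),\qquad \max_t\|b(t)\|_{L^d}\le\eps_0,\qquad b\in L^q_tL^p_x\ \text{ whenever }\ \frac dp+\frac1q>1,
\end{equation}
such that every Borel representative of $b$ has the following property.

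\smallskip
\noindent{\rm(NU)} For all $0\le s<T\le1$, every continuous curve $\gamma:[s,T]\to\R^d$ and every $\eps>0$, there is a weak solution of \eqref{sde} on $[s,T]$ such that $\E\int_s^T|b(t,X_t)|\,dt<\infty$ and, almost surely,
\[
X_s=\gamma(s),\qquad X_T=\gamma(T),\qquad \max_{t\in[s,T]}|X_t-\gamma(t)|\le\eps .
\]
\end{theorem}

By varying $\gamma(T)$ we obtain, from every $(s,x)$ and on every interval $[s,T]$, a continuum of solutions with mutually singular laws. The laws of the solutions starting from $(s,x)$ form a convex set, so they are weakly dense among all probability measures on paths issuing from $x$. By the Yamada--Watanabe theorem, pathwise uniqueness fails as well. Consequently no class of drifts containing the small divergence-free elements of $C_tL^d_x$ admits an unconditional uniqueness theorem.

The superposition principle of Figalli and Trevisan \cite{Fig08,Tre16} turns probability solutions of \eqref{fp} into weak solutions of \eqref{sde}. It reduces Theorem \ref{t:main} to a statement about densities. We call \emph{profile} on a compact interval $I\subset[0,1]$ a nonnegative, compactly supported Lipschitz function $\rho$ on $I\times\R^d$ with $\int\rho(t,x)\,dx=1$ for every $t\in I$. We write $\|\cdot\|_1$ for the $L^1$ norm in space and time, while $\|\cdot\|_{L^p}$ refers to the space variable only.

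\begin{theorem}\label{t:dens}
Let $d\ge2$ and $\eps_0,\eps_1,\eps_2,\dots>0$. For every $i\ge1$ let $\bar\rho_i$ be a profile on an interval $I_i$, and assume that $\partial_t\bar\rho_i+\diver F_i=0$ for some integrable $F_i$ which vanishes a.e. on $\{\bar\rho_i=0\}$. Then there are a divergence-free field $b$ satisfying \eqref{class} and probability densities $\rho_i\in C(I_i;L^1(\R^d))$ such that, for every $i$,
\begin{itemize}
\item[(i)] $\rho_i$ solves \eqref{fp} and $\|b\rho_i\|_1\le C(d)\,(\|F_i\|_1+\|\nabla\bar\rho_i\|_1)$;
\item[(ii)] $\rho_i=\bar\rho_i$ at both endpoints of $I_i$, and $\max_t\|\rho_i(t)-\bar\rho_i(t)\|_{L^1}\le\eps_i$;
\item[(iii)] for every $t\in I_i$, $\rho_i(t,\cdot)$ vanishes a.e. on $\{\bar\rho_i(t,\cdot)=0\}$.
\end{itemize}
\end{theorem}

Convex integration for linear transport goes back to \cite{MSz18}. Travelling blobs were introduced in \cite{MS20} and adapted to positive densities in \cite{BCDL21}. Our starting point is the idea of Pitcho and Sorella \cite{PS23}: many densities are iterated together with one vector field, each building block of the field interacts with only one of them, and the negative corrector is placed where that density is positive. This preserves both sign and support, here even in the presence of diffusion. We also borrow the use of a single blob at a time from \cite{BCK24a,BCK24b,CCK25}, a temporal corrector in the spirit of \cite{CL21}, and the device of letting new densities enter along the iteration from \cite{Lu26}.

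These tools alone do not reach $C_tL^d_x$. A blob of radius $r$ outruns diffusion only if its speed is much larger than $1/r$, and a field carrying it at that speed is large in $L^d$. We add two ideas.

The first is that \emph{the drift does not carry the blob}. The blob moves in a direction $\xi$ with speed $K/r$, where $K$ is large, while the drift has size $\kappa/r$, where $\kappa$ is small. Nearly all the flux therefore stays in the error. The advantage is that the diffusive flux is added to this large vector, and so raises the $L^1$ norm of the error only at second order (Lemma \ref{l:fisher}). The relative loss is of order $K^{-2}$ and the relative gain is $\kappa/K$. For a suitable $K\sim1/\kappa$ the error contracts by a factor $1-c\kappa^2$.

The second is that this step can be repeated any number of times at no cost in $C_tL^d_x$. Each new block is active for a very short time, during which we switch off the previous blocks of the same stage.

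Finally we show that the last condition in \eqref{class} cannot be improved when $p\ge d+1$ and $q\ge 2$.

\begin{theorem}\label{t:ae}
Let $d\ge2$, $d+1\le p<\infty$ and $2\le q\le\infty$ with $d/p+1/q\le1$. Let $b\in L^q([0,1];L^p(\R^d))$ be Borel and divergence-free. Then, for a.e. $x\in\R^d$, all weak solutions of \eqref{sde} on $[0,1]$ with $X_0=x$ have the same law.
\end{theorem}

Thus, for divergence-free drifts in $L^p_{t,x}$, the threshold for almost everywhere uniqueness in law is exactly $p=d+1$, one less than the Ladyzhenskaya--Prodi--Serrin exponent. Existence, and uniqueness within restricted classes of solutions, were studied for supercritical drifts in \cite{ZZ21,HZ23}. Theorem \ref{t:ae} puts no restriction on the solutions. It covers all divergence-free fields in $L^2_tH^1_x(\R^3)$; for Leray solutions of the Navier--Stokes equations see \cite{Gal25}. Counterexamples with $q<2$ can be found in \cite{MoSo25}. We do not treat supercritical exponents with $d<p<d+1$ and $d/p+1/q\le1$. The proof of Theorem \ref{t:ae} is independent of the rest of the paper and occupies Section \ref{s:ae}.

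\section{Preliminary lemmas}

\subsection{Superposition principle}
The next statement is \cite[Theorem 2.5]{Tre16} for a constant diffusion matrix, combined with the equivalence between martingale solutions and weak solutions.

\begin{lemma}\label{l:sp}
Let $(\mu_t)_{t\in[s,T]}$ be a weakly continuous curve of probability measures on $\R^d$ which solves \eqref{fp} on $(s,T)\times\R^d$ and satisfies $\int_s^T\!\int|b|\,d\mu_t\,dt<\infty$. Then there is a weak solution of \eqref{sde} on $[s,T]$ such that $X_t$ has law $\mu_t$ for every $t\in[s,T]$.
\end{lemma}

\subsection{Building blocks}
Let $\phi(x)=c\exp(-1/(1-|x|^2))$ in $B_1$ and $\phi=0$ elsewhere, with $\int\phi=1$. Its Fisher information
\[
\mathcal I:=\int_{B_1}\frac{|\nabla\phi|^2}{\phi}
\]
is finite. We set $\phi_\lambda=\lambda^{-d}\phi(\cdot/\lambda)$ and note that
\begin{equation}\label{dilation}
\partial_\lambda\phi_\lambda=-\diver\Big(\frac x\lambda\,\phi_\lambda\Big).
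\end{equation}

\begin{lemma}\label{l:fisher}
For every unit vector $\xi$ and every $a>0$ we have $\|a\xi\phi+\nabla\phi\|_{L^1}\le a+\mathcal I/(2a)$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality and $\int\nabla\phi=0$,
\[
\|a\xi\phi+\nabla\phi\|_{L^1}^2\le\int_{B_1}\frac{|a\xi\phi+\nabla\phi|^2}{\phi}=a^2+\mathcal I\le\Big(a+\frac{\mathcal I}{2a}\Big)^2.\qedhere
\]
\end{proof}

Fix $\psi\in C^\infty_c(B_2)$ with $\psi(x)=x_2$ on $B_1$, and let $V=(\partial_2\psi,-\partial_1\psi,0,\dots,0)$. For each unit vector $\xi$ choose an orthogonal matrix $O$ with $Oe_1=\xi$ and set $V_\xi(x)=OV(O^Tx)$. Then $V_\xi$ is divergence-free and equals $\xi$ on $B_1$. A \emph{vortex of strength at most $\kappa$} is a field of the form
\[
x\mapsto\frac{\kappa'}{r}\,V_\xi\Big(\frac{x-z}{r}\Big),\qquad 0\le\kappa'\le\kappa,\quad 0<r\le1,\quad z\in\R^d .
\]
Let $\mathcal B$ be the space of finite sums of fields $g(t)V_\xi((x-z(t))/r)$, with $g$ and $z$ continuous on $[0,1]$. Its elements are bounded, divergence-free, and continuous in time with values in every $L^p$. Let $\mathcal V_\kappa$ be the set of $v\in\mathcal B$ such that, for every $t$, $v(t,\cdot)$ is a single vortex of strength at most $\kappa$. By scaling,
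\begin{equation}\label{vortex}
\max_t\|v(t)\|_{L^p}\le\kappa\|V\|_{L^p}\qquad\text{for all } v\in\mathcal V_\kappa \text{ and } 1\le p\le d .
\end{equation}

\subsection{Elementary errors}
Let $I$ be a compact interval, let $U$ be relatively open in $I\times\R^d$, and let $L\ge1$. An \emph{$L$-elementary error in $U$} is a vector field
\begin{equation}\label{elem}
G(t,x)=a\,\mathbf 1_J(t)\,\xi\int_0^{L\ell}\phi_\ell(x-y-s\xi)\,ds,
\end{equation}
where $a>0$, $0<\ell\le1$, $|\xi|=1$, $J$ is a compact interval in the interior of $I$, and $J\times\overline B_{(L+1)\ell}(y)\subset U$. With $y'=y+L\ell\xi$ we have
\begin{equation}\label{divG}
\|G\|_1=a|J|L\ell,\qquad \diver G=a\mathbf 1_J\,\big(\phi_\ell(\cdot-y)-\phi_\ell(\cdot-y')\big).
\end{equation}
Our contraction factor will be close to $1$, so it matters that no constant is lost in the following decomposition.

\begin{lemma}\label{l:dec}
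Let $R\in L^1(I\times\R^d;\R^d)$ vanish a.e. outside $U$, and let $L\ge1$ and $\eta>0$. There are finitely many $L$-elementary errors $G_k$ in $U$ such that
\[
\Big\|R-\sum_kG_k\Big\|_1\le\eta,\qquad\sum_k\|G_k\|_1\le\|R\|_1+\eta .
\]
\end{lemma}

\begin{proof}
The field $R$ is an $L^1$ limit of step functions built on finitely many disjoint compact boxes $J\times Q\subset U$, with $J$ in the interior of $I$. So we may assume $R=c\,\xi\mathbf 1_{J\times Q}$ with $c>0$ and $|\xi|=1$. The function
\[
\omega_\ell=\frac1{L\ell}\int_0^{L\ell}\phi_\ell(\cdot-s\xi)\,ds
\]
is a smooth probability density supported in $\overline B_{(L+1)\ell}$. Hence $\mathbf 1_Q*\omega_\ell\to\mathbf 1_Q$ in $L^1$ as $\ell\to0$, and for small $\ell$ we have $J\times\overline B_{(L+1)\ell}(y)\subset U$ for all $y\in Q$. For fixed $\ell$, the convolution is the $L^1$ limit of Riemann sums $\sum_k|Q_k|\,\omega_\ell(\cdot-y_k)$, where the sets $Q_k\ni y_k$ partition $Q$. The fields $G_k=c|Q_k|\mathbf 1_J\,\xi\,\omega_\ell(\cdot-y_k)$ are $L$-elementary and $\sum_k\|G_k\|_1=\|R\|_1$.
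\end{proof}

\section{Iteration scheme}

Given $b\in\mathcal B$, a \emph{subsolution for $b$} is a pair $(\rho,R)$ in which $\rho$ is a profile on some interval $I$, the field $R\in L^1(I\times\R^d;\R^d)$ vanishes a.e. on $\{\rho=0\}$, and
\begin{equation}\label{defect}
\partial_t\rho+\diver(b\rho)-\Delta\rho=-\diver R
\end{equation}
in the interior of $I\times\R^d$. We write $\tilde\rho\sim\rho$ if $\tilde\rho$ and $\rho$ are profiles on the same interval, agree at its endpoints, and satisfy $\{\tilde\rho>0\}=\{\rho>0\}$. One stage of the iteration is described by the next proposition.

\begin{prop}\label{p:stage}
Let $\kappa,\alpha\in(0,1)$ and $\eta>0$. Let $b\in\mathcal B$ and let $(\rho_i,R_i)$, $1\le i\le N$, be subsolutions for $b$. Then there are $v\in\mathcal V_\kappa$ and subsolutions $(\tilde\rho_i,\tilde R_i)$ for $b+v$ such that, for every $i$,
\begin{itemize}
\item[(a)] $\|\tilde R_i\|_1\le\eta$;
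\item[(b)] $\|(b+v)\tilde\rho_i-b\rho_i\|_1\le4\|R_i\|_1+\eta$;
\item[(c)] $\tilde\rho_i\sim\rho_i$ and $\max_t\|\tilde\rho_i(t)-\rho_i(t)\|_{L^1}\le\eta$;
\item[(d)] $\int_0^1\|v(t)\|_{L^\infty}^\alpha\,dt\le\eta$.
\end{itemize}
\end{prop}

\subsection{Choice of the parameters}
The strength $\kappa$ determines the speed of the blobs, the contraction rate and the shape of the elementary errors through
\begin{equation}\label{param}
K:=\kappa+\frac{\mathcal I}{\kappa},\qquad\delta:=\frac{\kappa}{4K},\qquad L:=\frac2\delta .
\end{equation}
Lemma \ref{l:fisher} with $a=K-\kappa$ then gives
\begin{equation}\label{key}
\|(K-\kappa)\xi\phi+\nabla\phi\|_{L^1}\le K-\frac\kappa2=(1-2\delta)K .
\end{equation}
A stage consists of finitely many steps. Each step acts on one elementary error of one density.

\begin{lemma}\label{l:step}
Let $b\in\mathcal B$ and $v\in\mathcal V_\kappa$, and let $(\rho_i,R_i)$, $1\le i\le N$, be subsolutions for $b+v$. Fix an index $i_0$ and an $L$-elementary error $G$ in $\{\rho_{i_0}>0\}$. Put $G_{i_0}=G$ and $G_i=0$ for $i\ne i_0$. For all $\alpha\in(0,1)$ and $\eta>0$ there are $\tilde v\in\mathcal V_\kappa$ and subsolutions $(\tilde\rho_i,\tilde R_i)$ for $b+\tilde v$ such that, for every $i$,
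\begin{align}
&\|\tilde R_i-(R_i-G_i)\|_1\le(1-\delta)\|G_i\|_1+\eta,\label{s1}\\
&\|(b+\tilde v)\tilde\rho_i-(b+v)\rho_i\|_1\le4\delta\|G_i\|_1+\eta,\label{s2}\\
&\tilde\rho_i\sim\rho_i,\qquad\max_t\|\tilde\rho_i(t)-\rho_i(t)\|_{L^1}\le\eta,\label{s3}\\
&\int_0^1\|\tilde v(t)\|_{L^\infty}^\alpha\,dt\le\int_0^1\|v(t)\|_{L^\infty}^\alpha\,dt+\eta .\label{s4}
\end{align}
\end{lemma}

\subsection{Definition of the perturbation}
Let $G$ be as in \eqref{elem}, and write $\rho=\rho_{i_0}$ and $R=R_{i_0}$. The perturbation depends on a large integer $n$ and on a small radius $r<\ell$, chosen in this order. Divide $J$ into $n$ equal intervals $[t_k,t_{k+1}]$, $0\le k<n$, and set
\begin{equation}\label{mtau}
m:=\frac{a|J|}{n},\qquad\tau:=\frac{L\ell\,r}{K},\qquad\text{so that}\qquad \|G\|_1=mnL\ell=mn\tau\frac Kr .
\end{equation}
We require $\tau+2r^2<|J|/n$. In the $k$-th interval a blob is loaded with mass $m$ at $y$, travels to $y'$ and is unloaded. To describe this we use three continuous functions of time, each affine on the interval indicated and constant before and after it:
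\begin{itemize}
\item $h^{\rm in}_k$ goes from $0$ to $1$ on $[t_k,\,t_k+r^2]$;
\item $z_k$ goes from $y$ to $y'$ on $[t_k+r^2,\,t_k+r^2+\tau]$, hence with velocity $K\xi/r$;
\item $h^{\rm out}_k$ goes from $0$ to $1$ on $[t_k+r^2+\tau,\,t_k+2r^2+\tau]$.
\end{itemize}
Let $S$ be the union of all these intervals, and let $S_0\subset S$ be the union of those of the second kind. Then $|S_0|=n\tau$ and $|S\setminus S_0|=2nr^2$. The functions $g_k=h_k^{\rm in}-h_k^{\rm out}$ take values in $[0,1]$ and have disjoint supports contained in $S$. The principal perturbations are
\[
\tp(t,x):=m\sum_kg_k(t)\,\phi_r(x-z_k(t)),\qquad
w(t,x):=\frac\kappa r\sum_kg_k(t)\,V_\xi\Big(\frac{x-z_k(t)}{r}\Big).
\]
With $A(t)=a\,|J\cap(-\infty,t]|$, the corrector is
\[
\tc(t,x):=\Big(A-m\sum_kh_k^{\rm in}\Big)\phi_\ell(x-y)-\Big(A-m\sum_kh_k^{\rm out}\Big)\phi_\ell(x-y').
\]
Finally choose a continuous $\chi:[0,1]\to[0,1]$ with $\chi=1$ on $S$ and $|\{\chi\ne0\}|\le2|S|$, and define
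\[
\tilde v:=(1-\chi)v+w,\qquad\tilde\rho_{i_0}=\tilde\rho:=\rho+\tp+\tc,\qquad\tilde\rho_i:=\rho_i\quad\text{for } i\ne i_0 .
\]
We have $\tilde v=w$ at times in $S$, and $\tilde v=(1-\chi)v$ at all other times. Hence $\tilde v\in\mathcal V_\kappa$.

\section{Proof of Proposition \ref{p:stage}}

Sections \ref{s:pos}--\ref{s:err} prove Lemma \ref{l:step}. The constants in $O(\cdot)$ may depend on all the data of that lemma, but not on $n$ or $r$. Note that $m=O(1/n)$ and $|S|=O(nr)$.

\subsection{Estimates on the perturbation and positivity}\label{s:pos}
On $[t_k,t_{k+1}]$ the three functions $A$, $m\sum_j h^{\rm in}_j$ and $m\sum_j h^{\rm out}_j$ take values in $[km,(k+1)m]$, and outside $J$ they coincide. So the two coefficients in $\tc$ are bounded by $m$ and vanish outside $J$. Therefore
\begin{equation}\label{small}
\|\tc\|_{L^\infty_{t,x}}+\|\nabla\tc\|_{L^\infty_{t,x}}=O(1/n),\qquad\max_t\|(\tp+\tc)(t)\|_{L^1}\le3m .
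\end{equation}
Both $\tp$ and $\tc$ are Lipschitz, and their sum has zero integral at each time. Both are supported in the compact set
\[
Z:=J\times\overline B_{(L+1)\ell}(y)\subset\{\rho>0\}.
\]
Since $\tp\ge0$ and $\min_Z\rho>0$, for large $n$ we have $\tilde\rho>0$ on $Z$, whatever $r$ is. This proves \eqref{s3}.

Next, $\int_0^1\|w(t)\|^\alpha_{L^\infty}\,dt=O(nr^{1-\alpha})$, which gives \eqref{s4} for small $r$. Moreover $\tilde v=v$ whenever $\chi=0$. By \eqref{vortex} and H\"older's inequality, with $d'=d/(d-1)$,
\begin{equation}\label{others}
\|(\tilde v-v)\rho_i\|_1\le2|S|\cdot2\kappa\|V\|_{L^d}\max_t\|\rho_i(t)\|_{L^{d'}}=O(nr)\qquad\text{for every } i .
\end{equation}
For $i\ne i_0$ we set $\tilde R_i:=R_i-(\tilde v-v)\rho_i$. Then $(\rho_i,\tilde R_i)$ is a subsolution for $b+\tilde v$, and \eqref{s1}, \eqref{s2} follow from \eqref{others}. It remains to treat the index $i_0$.

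\subsection{Definition of the new error}
Let $u(t)=Kr^{-1}\xi\,\mathbf 1_{S_0}(t)$ be the velocity of the blob. Differentiating, and using \eqref{divG} in the second line, we find
\begin{align*}
\partial_t\tp+\diver(u\,\tp)&=m\sum_k\big(\dot h^{\rm in}_k\,\phi_r(\cdot-y)-\dot h^{\rm out}_k\,\phi_r(\cdot-y')\big),\\
\partial_t\tc&=\diver G-m\sum_k\big(\dot h^{\rm in}_k\,\phi_\ell(\cdot-y)-\dot h^{\rm out}_k\,\phi_\ell(\cdot-y')\big).
\end{align*}
By \eqref{dilation}, the field $H(x)=\int_r^\ell\frac x\lambda\,\phi_\lambda(x)\,d\lambda$ satisfies $\diver H=\phi_r-\phi_\ell$. It is supported in $\overline B_\ell$ and $\|H\|_{L^1}\le\ell$. Adding the two identities gives
\begin{equation}\label{cancel}
\partial_t(\tp+\tc)=\diver\big(G-R^{\rm load}-u\,\tp\big),
\end{equation}
where
\[
R^{\rm load}:=m\sum_k\big(\dot h_k^{\rm out}H(\cdot-y')-\dot h_k^{\rm in}H(\cdot-y)\big).
\]
Since $\tilde v\,\tp=w\,\tp$, the change of the flux is
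\begin{equation}\label{flux}
(b+\tilde v)\tilde\rho-(b+v)\rho=w\,\tp+R^{\rm lin},\qquad R^{\rm lin}:=(\tilde v-v)\rho+b\,\tp+(b+\tilde v)\tc .
\end{equation}
By \eqref{cancel} and \eqref{flux}, the density $\tilde\rho$ solves \eqref{defect} with drift $b+\tilde v$ and error
\begin{equation}\label{newR}
\tilde R_{i_0}:=R-G+R^{\rm main}+R^{\rm load}+\nabla\tc-R^{\rm lin},\qquad R^{\rm main}:=(u-w)\tp+\nabla\tp .
\end{equation}
Apart from $R$ and $(\tilde v-v)\rho$, all the terms are supported in $Z$. Hence $\tilde R_{i_0}$ vanishes a.e. on $\{\tilde\rho=0\}=\{\rho=0\}$, as required.

\subsection{Estimate on the new error}\label{s:err}
For $t\in S_0\cap[t_k,t_{k+1}]$ we have $g_k=1$, and $w=\kappa\xi/r$ on the support of $\tp$. Thus
\[
R^{\rm main}(t,x)=\frac{m}{r^{d+1}}\,\big[(K-\kappa)\xi\phi+\nabla\phi\big]\Big(\frac{x-z_k(t)}r\Big).
\]
For $t\in S\setminus S_0$ we have $u=0$, so $\|R^{\rm main}(t)\|_{L^1}\le mr^{-1}(\kappa+\|\nabla\phi\|_{L^1})$. From \eqref{key} and \eqref{mtau} we obtain
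\[
\|R^{\rm main}\|_1\le n\tau\,\frac mr\,(1-2\delta)K+O(r)=(1-2\delta)\|G\|_1+O(r).
\]
In the same way, by \eqref{param},
\[
\|w\,\tp\|_1\le|S|\,\frac{m\kappa}{r}=4\delta\|G\|_1+O(r),\qquad
\|R^{\rm load}\|_1\le2mn\ell=\delta\|G\|_1 .
\]
As $b$ is bounded, $\|b\,\tp\|_1=O(m|S|)=O(r)$. By \eqref{vortex} the field $b+\tilde v$ is bounded in $C_tL^d_x$ independently of $n$ and $r$, so \eqref{small} gives $\|(b+\tilde v)\tc\|_1=O(1/n)$. Together with \eqref{others} this yields
\[
\|R^{\rm lin}\|_1+\|\nabla\tc\|_1=O(1/n)+O(nr).
\]
We insert these bounds in \eqref{newR} and \eqref{flux}, and choose first $n$ large and then $r$ small. This proves \eqref{s1} and \eqref{s2} for $i=i_0$, and with them Lemma \ref{l:step}.

\subsection{Conclusion of the stage}
Suppose we are given $v\in\mathcal V_\kappa$, subsolutions $(\rho_i,R_i)$ for $b+v$, and a tolerance $\eta'>0$. Decompose each $R_i$ by Lemma \ref{l:dec} with $U=\{\rho_i>0\}$. Then apply Lemma \ref{l:step} to the finitely many elementary errors so obtained, one after the other. This is allowed because the sets $\{\rho_i>0\}$ never change. We call this procedure a \emph{round}. If the tolerances in the two lemmas are small enough, summing \eqref{s1} and \eqref{s2} over the round gives
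\[
\|\tilde R_i\|_1\le(1-\delta)\|R_i\|_1+\eta',\qquad
\|(b+\tilde v)\tilde\rho_i-(b+v)\rho_i\|_1\le4\delta\|R_i\|_1+\eta'.
\]
Moreover $\tilde v\in\mathcal V_\kappa$, and \eqref{s3}, \eqref{s4} hold for the whole round with $\eta'$ in place of $\eta$.

Now start from the data of Proposition \ref{p:stage} and $v=0$. Choose $M$ such that $(1-\delta)^M\max_i\|R_i\|_1\le\eta/2$, and perform $M$ rounds. After $j$ rounds the $i$-th error has norm at most $(1-\delta)^j\|R_i\|_1+j\eta'$. The total change of the $i$-th flux is therefore at most
\[
\sum_{j=0}^{M-1}\Big(4\delta\big((1-\delta)^j\|R_i\|_1+j\eta'\big)+\eta'\Big)\le4\|R_i\|_1+2M^2\eta' .
\]
With $\eta'=\eta/(2M^2)$ we obtain (a)--(d). \qed

\section{Proof of main results}

\subsection{Proof of Theorem \ref{t:dens}}
After decreasing $\eps_i$ we may assume $\eps_i\le\min\{1,\|\nabla\bar\rho_i\|_1\}$ for $i\ge1$. For $j\ge1$ set
\[
\kappa_j=2^{-j}\min\Big\{1,\frac{\eps_0}{\|V\|_{L^d}}\Big\},\qquad\alpha_j=1-2^{-j},\qquad\eta_j=2^{-j}\min_{1\le i\le j}\eps_i .
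\]
Let $b_0=0$. Suppose we have constructed $b_{j-1}=v_1+\dots+v_{j-1}$, with $v_k\in\mathcal V_{\kappa_k}$, and subsolutions $(\rho_{j-1,i},R_{j-1,i})$ for $b_{j-1}$, for $1\le i<j$. We add to this family the pair
\[
\rho_{j-1,j}:=\bar\rho_j,\qquad R_{j-1,j}:=F_j+\nabla\bar\rho_j-b_{j-1}\bar\rho_j .
\]
It is a subsolution for $b_{j-1}$, since $\nabla\bar\rho_j=0$ a.e. on $\{\bar\rho_j=0\}$. By \eqref{vortex} we have $\|b_{j-1}(t)\|_{L^d}\le\|V\|_{L^d}$. The H\"older and Sobolev inequalities then give
\begin{equation}\label{entry}
\|b_{j-1}\bar\rho_j\|_1+\|R_{j-1,j}\|_1\le C(d)\,(\|F_j\|_1+\|\nabla\bar\rho_j\|_1).
\end{equation}
Proposition \ref{p:stage}, with parameters $\kappa_j,\alpha_j,\eta_j$, yields $v_j\in\mathcal V_{\kappa_j}$ and subsolutions $(\rho_{j,i},R_{j,i})$, $1\le i\le j$, for $b_j=b_{j-1}+v_j$.

By \eqref{vortex} the series $b=\sum_jv_j$ converges in $C([0,1];L^p)$ for every $p\le d$. Its sum is divergence-free and $\|b(t)\|_{L^d}\le\eps_0$. Let $\alpha\in(0,1)$. As soon as $\alpha_j\ge\alpha$, property (d) and H\"older's inequality give $\int_0^1\|v_j\|_{L^\infty}^\alpha\,dt\le2^{-j\alpha}$. Hence
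\[
\int_0^1\|b(t)\|_{L^\infty}^\alpha\,dt\le\sum_j\int_0^1\|v_j(t)\|_{L^\infty}^\alpha\,dt<\infty .
\]
For $p>d$ we have $\|b(t)\|_{L^p}\le\eps_0^{d/p}\|b(t)\|_{L^\infty}^{1-d/p}$. So $b\in L^q_tL^p_x$ whenever $q(1-d/p)<1$, and \eqref{class} is proved.

Fix $i$, and note that $\sum_{j\ge i}\eta_j\le\eps_i$. By (c), the densities $\rho_{j,i}$ converge in $C(I_i;L^1)$ as $j\to\infty$, and the limit $\rho_i$ satisfies (ii) and (iii). By (a) and (b),
\[
\sum_{j\ge i}\|b_j\rho_{j,i}-b_{j-1}\rho_{j-1,i}\|_1\le4\|R_{i-1,i}\|_1+5\eps_i .
\]
Thus $b_j\rho_{j,i}$ converges in $L^1$. The limit is $b\rho_i$, because both factors converge a.e. along a subsequence. The last display and \eqref{entry} give the bound in (i). Since $\|R_{j,i}\|_1\to0$, we can pass to the limit in \eqref{defect}, and $\rho_i$ solves \eqref{fp}. \qed

\subsection{Proof of Theorem \ref{t:main}}
Consider all the profiles of the form
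\[
\bar\rho(t,x)=\phi_{\lambda(t)}(x-c(t)),\qquad t\in I=[t',t''],
\]
where $0\le t'<t''\le1$ are rational, and $\lambda:I\to(0,\infty)$, $c:I\to\R^d$ are affine with rational values at $t'$ and $t''$. There are countably many of them. By \eqref{dilation}, $\partial_t\bar\rho+\diver F=0$ with $F=(\dot c+\dot\lambda\,(x-c)/\lambda)\bar\rho$. We apply Theorem \ref{t:dens} to this family and fix any Borel representative of the resulting field $b$. The solution $\rho$ associated with $\bar\rho$ equals $\bar\rho$ at times $t'$ and $t''$, is supported in $\overline B_{\lambda(t)}(c(t))$ at time $t$, and satisfies
\begin{equation}\label{cost}
\|b\rho\|_1\le C\Big(|c(t'')-c(t')|+|\lambda(t'')-\lambda(t')|+\frac{t''-t'}{\min_I\lambda}\Big).
\end{equation}

Let $s,T,\gamma,\eps$ be as in (NU). Take a Lipschitz curve $\bar\gamma$ with the same endpoints as $\gamma$ and with $|\bar\gamma-\gamma|\le\eps/4$. Choose a strictly increasing sequence of rational times $(t_k)_{k\in\Z}$, tending to $s$ as $k\to-\infty$ and to $T$ as $k\to+\infty$, such that
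\[
\sum_{k\in\Z}2^{|k|}(t_{k+1}-t_k)<\infty .
\]
After inserting finitely many more times, we may also assume that $\bar\gamma$ oscillates by at most $\eps/4$ on each $[t_k,t_{k+1}]$. Fix a rational $\lambda_0\in(0,\eps/4]$, set $\lambda_k=2^{-|k|}\lambda_0$, and choose $c_k\in\Q^d$ with $|c_k-\bar\gamma(t_k)|\le\lambda_k$.

On $[t_k,t_{k+1}]$ let $\rho$ be the solution associated with the profile that joins $(\lambda_k,c_k)$ to $(\lambda_{k+1},c_{k+1})$. The pieces agree at the times $t_k$. So $\rho\in C((s,T);L^1)$, and $\rho$ solves \eqref{fp} on $(s,T)\times\R^d$. By construction $\rho(t)$ is supported in $\overline B_\eps(\gamma(t))$. It converges weakly to the Dirac mass at $\gamma(s)$ as $t\downarrow s$, and to the Dirac mass at $\gamma(T)$ as $t\uparrow T$. By \eqref{cost},
\[
\int_s^T\!\!\int|b|\rho\le C\Big(\Lip\bar\gamma+\sum_k\lambda_k+\sum_k\frac{t_{k+1}-t_k}{\lambda_k}\Big)<\infty .
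\]
None of these properties depends on the representative of $b$. Lemma \ref{l:sp} gives a weak solution $X$ with these marginals. Almost surely $X_s=\gamma(s)$, $X_T=\gamma(T)$, and $|X_t-\gamma(t)|\le\eps$ for all rational $t$, hence for all $t$ by continuity. \qed

\begin{remark}
At each time $v_j$ is a single vortex of strength at most $\kappa_j$, and $\sum_j\kappa_j<\infty$. Hence $b$ is also continuous in time, with norm at most $C\eps_0$, with values in other spaces that scale like $L^d$, such as $L^{d,1}$, $\dot W^{1,d/2}$ and $\dot H^{d/2-1}$.
\end{remark}

\section{Almost everywhere uniqueness for $p\ge d+1$}\label{s:ae}

We now prove Theorem \ref{t:ae}. The notation of this section is independent of the previous ones. Replacing $q$ by $\min\{q,d+1\}$ preserves the hypotheses, so we assume $q\le d+1$. Define $p_0$ by $d/p_0+1/q=1$. Then
\[
2\le q\le d+1\le p_0\le p .
\]
Constants $C$ depend only on $d,p,q$.

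Along an arbitrary solution the drift is not known to be square integrable in time, so Girsanov's theorem does not apply directly. We will average the rough part of the drift over short time steps, delay it by one step, and apply Girsanov's theorem to the modified process.

\subsection{Occupation estimate}
We use the following case of Krylov's estimate for semimartingales \cite{Kr86}. Let $Y_t=Y_0+\sqrt2W_t+\int_0^t\beta_s\,ds$, where $Y_0$ is $\mathcal F_0$-measurable, $\beta$ is progressively measurable and $\int_0^1|\beta_s|\,ds\le2$ almost surely. Then, for every Borel $g\ge0$,
\begin{equation}\label{krylov}
\E\int_0^1g(t,Y_t)\,dt\le C\|g\|_{L^{d+1}([0,1]\times\R^d)} .
\end{equation}

\begin{lemma}\label{l:occ}
Let $Y$ be a process of the same form on $[0,h]$, with $\int_0^h|\beta_s|\,ds\le2\sqrt h$ almost surely. For every Borel $g\ge0$,
\[
\Big(\E\Big(\int_0^hg(t,Y_t)\,dt\Big)^4\Big)^{1/4}\le Ch^{d/(2p_0)}\|g\|_{L^q([0,h];L^{p_0})}.
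\]
\end{lemma}

\begin{proof}
By parabolic scaling we may take $h=1$. By \eqref{krylov} and duality, for a.e. $t$ the law of $Y_t$ has a density $\rho_t$, and $\iint\rho^{(d+1)/d}\le C$. Interpolating with $\|\rho_t\|_{L^1}=1$ gives
\[
\|\rho_t\|_{L^{p_0'}}^{q'}\le\int\rho_t^{(d+1)/d}\,dx .
\]
Therefore $\E\int_0^1g(t,Y_t)\,dt\le\Lambda:=C\|g\|_{L^q_tL^{p_0}_x}$. We can apply the same argument from time $s$ on, under $\Prob(\,\cdot\,|B)$ with $B\in\mathcal F_s$. This shows that $\E[\int_s^1g(t,Y_t)\,dt\,|\,\mathcal F_s]\le\Lambda$. Writing the fourth power as an iterated integral and conditioning repeatedly, we bound its expectation by $4!\,\Lambda^4$.
\end{proof}

\subsection{The delayed process}
Let $\bar b$ be a space-time mollification of $b$, extended by zero outside $[0,1]$. It is divergence-free and bounded, with bounded derivatives. Put $f=b-\bar b$, and let $Q_x$ be the law of the solution with drift $\bar b$ starting from $(0,x)$. Fix $\delta\in(0,1)$ and take $h=1/n$ so small that
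\[
h\|\bar b\|_\infty\le\sqrt h,\qquad 4h\|\nabla\bar b\|^2_\infty\le\delta .
\]
Set $t_k=kh$ and $I_k=[t_k,t_{k+1}]$ for $0\le k<n$.

Let $X$ be any weak solution of \eqref{sde} with $X_0=x$. With the convention $\inf\emptyset=\infty$, define
\begin{gather*}
\zeta:=\inf\Big\{t\in[0,1]:\ \sum_k\Big(\int_{I_k\cap[0,t]}|f(s,X_s)|\,ds\Big)^2\ge\delta h\Big\},\\
a_k:=\int_{I_k\cap[0,\zeta]}|f(s,X_s)|\,ds,\qquad A_t:=\int_0^{t\wedge\zeta}f(s,X_s)\,ds .
\end{gather*}
By continuity $\sum_ka_k^2\le\delta h$, with equality on $\{\zeta\le1\}$. In particular $a_k\le\sqrt h$. Let $\hat X$ be the pathwise solution of
\[
\hat X_t=x+\int_0^t\bar b(s,\hat X_s)\,ds+A_t+\sqrt2W_t .
\]
It is adapted and coincides with $X$ up to time $\zeta$. Let $\hat A$ be the continuous process which vanishes on $I_0$ and has derivative $(A_{t_k}-A_{t_{k-1}})/h$ on $I_k$ for $k\ge1$. Set $Y:=\hat X-A+\hat A$. For $t\in I_k$, with $a_{-1}=0$,
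\begin{equation}\label{close}
|Y_t-\hat X_t|\le a_{k-1}+a_k\le2\sqrt h .
\end{equation}
The process $Y$ is adapted and solves $dY=(\bar b(t,Y)+u)\,dt+\sqrt2\,dW$, where $u=\bar b(t,\hat X)-\bar b(t,Y)+\hat A'$. Almost surely
\[
\int_0^1|u|^2\,dt\le8h\|\nabla\bar b\|_\infty^2+\frac2h\sum_ka_k^2\le4\delta .
\]
By Girsanov's theorem, the relative entropy of the law of $Y$ with respect to $Q_x$ is at most $\frac14\E\int_0^1|u|^2\,dt\le\delta$. Pinsker's inequality then gives
\begin{equation}\label{pinsker}
\Big|\E\,\Phi(Y)-\int\Phi\,dQ_x\Big|\le\sqrt\delta\qquad\text{for every Borel }\Phi:C([0,1];\R^d)\to[0,1].
\end{equation}

\subsection{Estimate on the stopping time}
Let $M=4+\sqrt{2/h}\,\max_{t\in I_k}|W_t-W_{t_k}|$. This variable is independent of $\mathcal F_{t_k}$, and $\Prob(M\ge j-1)\le Ce^{-4j}$. On $I_k$ the drift of $\hat X$ has total variation at most $2\sqrt h$, so \eqref{close} gives $|\hat X_t-Y_{t_k}|\le M\sqrt h$. Hence
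\[
a_k\le\sum_{j\ge1}\mathbf 1_{\{j-1\le M<j\}}\int_{I_k}\big(|f|\,\mathbf 1_{B_{j\sqrt h}(Y_{t_k})}\big)(t,\hat X_t)\,dt .
\]
We condition on $\mathcal F_{t_k}$ and use the inequalities of Minkowski and H\"older together with Lemma \ref{l:occ}. This yields
\begin{equation}\label{ak}
\E[a_k^2\,|\,\mathcal F_{t_k}]\le h^2\Psi_k(Y_{t_k})^2,\qquad
\Psi_k(y):=Ch^{\frac d{2p_0}-1}\sum_{j\ge1}e^{-j}\|f\|_{L^q(I_k;L^{p_0}(B_{j\sqrt h}(y)))} .
\end{equation}
Since $q\le p$ and $p_0\le p$, Minkowski's and Young's inequalities show that the function $y\mapsto\|f\|_{L^q(I_k;L^{p_0}(B_R(y)))}$ has $L^p$ norm at most $|B_R|^{1/p_0}\|f\|_{L^q(I_k;L^p)}$. Hence $\|\Psi_k\|_{L^p}\le Ch^{-1/q}\|f\|_{L^q(I_k;L^p)}$. As $q\ge2$, it follows that
\begin{equation}\label{psi}
\sum_kh\|\Psi_k\|_{L^p}^2\le\Big(\sum_kh\|\Psi_k\|_{L^p}^q\Big)^{2/q}\le C\|f\|^2_{L^q_tL^p_x}.
\end{equation}

For a path $\omega$ put $\Gamma(\omega)=\sum_kh\Psi_k(\omega_{t_k})^2$, and let $\Gamma_n(x)=\int\Gamma\,dQ_x$. The events
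\[
E_k=\Big\{\sum_{j\le k}h\Psi_j(Y_{t_j})^2\le\delta^2\Big\}
\]
belong to $\mathcal F_{t_k}$, so \eqref{ak} gives $\E\sum_k\mathbf 1_{E_k}a_k^2\le\delta^2h$. On the event $\{\zeta\le1,\ \Gamma(Y)\le\delta^2\}$ the sum inside this expectation equals $\delta h$. By Markov's inequality and \eqref{pinsker},
\begin{equation}\label{zeta}
\Prob(\zeta\le1)\le\delta+\Prob(\Gamma(Y)>\delta^2)\le2\sqrt\delta+\delta^{-2}\Gamma_n(x).
\end{equation}

\subsection{Proof of Theorem \ref{t:ae}}
Let $\Phi:C([0,1];\R^d)\to[0,1]$ be Lipschitz. By \eqref{close}, \eqref{pinsker} and \eqref{zeta},
\[
\Big|\E\,\Phi(X)-\int\Phi\,dQ_x\Big|\le3\sqrt\delta+\delta^{-2}\Gamma_n(x)+2\sqrt h\,\Lip\Phi .
\]
Set $\Gamma_*=\liminf_n\Gamma_n$. This function depends on $\bar b$, but not on $\delta$, on $\Phi$ or on the solution. Any two weak solutions $X,X'$ starting from $(0,x)$ therefore satisfy
\begin{equation}\label{two}
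|\E\,\Phi(X)-\E\,\Phi(X')|\le6\sqrt\delta+2\delta^{-2}\Gamma_*(x).
\end{equation}
Since $\bar b$ is divergence-free, its diffusion preserves Lebesgue measure, and its transition operators are contractions of $L^{p/2}$. By \eqref{psi} and Fatou's lemma,
\[
\|\Gamma_*\|_{L^{p/2}}\le C\|b-\bar b\|_{L^q_tL^p_x}^2 .
\]
As $p,q<\infty$, we can choose a sequence of mollifications along which $\Gamma_*(x)\to0$ for a.e. $x$. For such $x$, the left-hand side of \eqref{two} is at most $6\sqrt\delta$ for every $\delta\in(0,1)$ and every $\Phi$. Hence $X$ and $X'$ have the same law. \qed

\end{document}
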